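# Harnack inequalities for Hörmander operators with measurable coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the De Giorgi–Nash–Moser theorem and the Krylov–Safonov theorem for every system of smooth vector fields $X_0,\dots,X_m$ satisfying Hörmander's condition, where $X_0$ is a drift. The coefficients are only measurable and uniformly elliptic. We obtain Hölder estimates, weak and strong Harnack inequalities, and an Aleksandrov maximum principle. No group structure, time variable or restriction on the ellipticity ratio is assumed. Both theories follow from one higher-integrability theorem for nonnegative measures and one covering lemma.

## 1. Introduction

### 1.1 Setting

Let $X_0,\dots,X_m$ be smooth real vector fields on an open set $\Omega\subset\mathbb R^n$. Give $X_0$ weight 2 and $X_1,\dots,X_m$ weight 1, and let weights add under commutators. Let $Y_1,\dots,Y_J$ be these fields and their iterated commutators of weight at most $s$, with weights $d_1,\dots,d_J$. Our only assumption is:

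> For some $s\ge2$, the fields $Y_j$ span $\mathbb R^n$ at every point.

Locally this is exactly Hörmander's condition [H].

Let $d(x,y)$ be the infimum of the $r>0$ for which $x$ and $y$ are joined by a curve $\gamma:[0,1]\to\Omega$ with $\dot\gamma=\sum_j c_j(t)r^{d_j}Y_j$ and $|c(t)|\le1$. The balls of this metric are denoted $B(x,r)$. We write
$$Xu=(X_1u,\dots,X_mu),\qquad [u]_{\beta,B}=\Big(|B|^{-1}\int_B|u|^\beta\Big)^{1/\beta}.$$
In the operators below, repeated indices are summed from $1$ to $m$. Fix $0<\lambda\le\Lambda$. We treat two classes of equations.

**(D) Divergence form.** Let
$$Lu=X_i(a_{ij}X_ju)+b_iX_iu+X_0u,$$
where $a,b$ are measurable, $|a|,|b|\le\Lambda$ and $a\eta\cdot\eta\ge\lambda|\eta|^2$. A supersolution is a function with $u,Xu\in L^2_{\rm loc}$ and $Lu\le0$ in distributions. Suprema and infima are essential ones.

**(N) Nondivergence form.** Let $\mathcal A$ be the set of symmetric matrices with $\lambda I\le a\le\Lambda I$. Put
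$$L_{a,b}=a_{ij}X_iX_j+b_iX_i+X_0,\qquad \mathcal M^+\phi=\max L_{a,b}\phi,\qquad \mathcal M^-\phi=\min L_{a,b}\phi,$$
with extrema over $a\in\mathcal A$ and $|b|\le\Lambda$. A supersolution is a lower semicontinuous function with $\mathcal M^-u\le0$ in the viscosity sense.

In both cases, $u$ is a subsolution if $-u$ is a supersolution, and a solution if it is both. Class (N) contains all $C^2$ solutions of $L_{a(x),b(x)}u=0$ with measurable coefficients.

An *$r$-step* is one of the flow maps $e^{tX_i}$ with $i\ge1$, $|t|\le r$, or $e^{tX_0}$ with $|t|\le r^2$. It is *forward* unless it is $e^{tX_0}$ with $t<0$. Let $\mathcal R(x)$ be the set of points reached from $x$ by finitely many forward steps within $\Omega$. Let $\mathcal R_\ell(x,r)$ be the set reached by at most $\ell$ forward $r$-steps.

### 1.2 Results

All constants depend only on the fields, on $\lambda,\Lambda$, and on the sets and parameters named before them.

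**Theorem 1.** *Let $K\subset\Omega$ be compact. The following hold in both cases (D) and (N).*

*(a) There are $\alpha,C>0$ such that every solution in $\Omega$ satisfies*
$$\|u\|_{C^\alpha(K)}\le C\|u\|_{L^1(\Omega)}.$$

*(b) Suppose that $K$ lies in the interior of $\overline{\mathcal R(x_0)}$. There are $\beta,C>0$ and a neighbourhood $U$ of $x_0$ such that $\|u\|_{L^\beta(K)}\le C\inf_Uu$ for nonnegative supersolutions in $\Omega$, and*
$$\sup_Ku\le C\inf_Uu$$
*for nonnegative solutions.*

*(c) Given $\ell$ and $\varepsilon>0$, there are $\beta,c,C,r_0>0$ with the following property. If $x\in K$, $r\le r_0$ and $B(y,\varepsilon r)\subset\overline{\mathcal R_\ell(x,r)}$, then every nonnegative supersolution in $B(x,Cr)$ satisfies*
$$[u]_{\beta,B(y,\varepsilon r/3)}\le C\inf_{B(x,cr)}u .$$
*For solutions, the left side may be replaced by $\sup_{B(y,\varepsilon r/6)}u$.*

By Lemma 4, for suitable fixed $\ell,\varepsilon$ a ball as in (c) exists for all $x$ and $r$. If $X_0=0$, one can take $y=x$. For the heat equation in a cylinder, $X_0=-\partial_t$, and (b) allows exactly the compact sets at earlier times.

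**Theorem 2 (Aleksandrov estimate).** *For compact $K\subset\Omega$ there are $p<\infty$ and $\alpha,C,r_0>0$ such that the following holds. Let $x\in K$ and $r\le r_0$, and let $U\subset B=B(x,r)$ be open. If $u\in C(\overline U)$, $0\le g\in C(U)$ and $\mathcal M^+u\ge-g$ in $U$, then*
$$\sup_Uu\le\sup_{\partial U}u+Cr^2|B|^{-1/p}\|g\|_{L^p(U)}.\tag{1.1}$$
*If $u,g\in C(\Omega)$, $g\ge0$, $\mathcal M^+u\ge-g$ and $\mathcal M^-u\le g$, then*
$$\|u\|_{C^\alpha(K)}\le C\big(\|u\|_{L^\infty(\Omega)}+\|g\|_{L^p(\Omega)}\big).\tag{1.2}$$

For $u\in C^2$ and measurable coefficients, both estimates hold with $L_{a,b}u$ in place of $g$. Indeed, $\max(\mathcal M^-u,-\mathcal M^+u,0)$ is continuous and at most $|L_{a,b}u|$.

The central result is the following.

**Theorem 3.** *For compact $K\subset\Omega$ there are $q>1$ and $C,r_0>0$ such that the following holds. Let $B=B(x_0,R)$ with $x_0\in K$ and $R\le r_0$. Let $\mu,\nu$ be finite nonnegative measures with compact support in $B$, and let $a:B\to\mathcal A$ be Borel. Suppose that, for all smooth $\phi$,*
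$$\Big|\int(a_{ij}X_iX_j\phi+X_0\phi)\,d\mu\Big|\le\int\big(R^{-2}|\phi|+R^{-1}|X\phi|\big)\,d\nu.\tag{1.3}$$
*Then $\mu=f\,dx$ with $\|f\|_{L^q}\le C|B|^{1/q-1}\big(\mu(B)+\nu(B)\big)$.*

The proofs use compactness. The constants are therefore not explicit, and we do not determine the optimal exponents.

### 1.3 Previous results

For smooth coefficients, the Harnack inequality goes back to Bony [B].

*Divergence form.* The theory is classical when $X_1,\dots,X_m$ generate all spatial directions and the drift is $0$ or $-\partial_t$ [Lu, CCR]. For the kinetic equation, Hölder continuity is due to Wang and Zhang [WZ], and the Harnack inequality to Golse, Imbert, Mouhot and Vasseur [GIMV]. Guerand and Mouhot [GM] and Niebel and Zacher [NZ] developed a trajectorial method, and [NZ] names the Harnack inequality for general Hörmander operators as its goal. That method now covers Kolmogorov operators of every order, with sharp dependence on the ellipticity [A+, DMNZ].

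For general fields with a time variable, Dietert and Hirsch [DH] prove local boundedness and a fixed-scale measure-to-pointwise estimate, under hypotheses on the smooth problem. They defer the general Hölder estimate. Citti, Manfredini and Sire [CMS] treat Hölder continuity on homogeneous groups, through a Harnack-type inequality whose constant depends on the solution.

*Nondivergence form.* Earlier extensions of the Krylov–Safonov theorem [KS] assume regular coefficients [BBLU], a Cordes–Landis condition [GT, AT], or a special structure such as the Grushin plane [Mo]. The kinetic case was solved in September 2026. See Hao and Zhang [HZ], and the exposition by Loher, Mooney, Mouhot, Niebel, Silvestre and Zhu [L+] of a proof found by the AI model Astra. These proofs use Gaussian regularizations whose commutators with the kinetic equation are explicit. ([L+] also points to a collection of further ABP-type results, which I have not been able to consult.)

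To my knowledge, Theorems 1–3 are new for general Hörmander systems. Case (D) answers the question of [NZ]. Case (N) includes the Heisenberg group, all Carnot groups, and Kolmogorov operators of every order, with arbitrary ellipticity ratio.

### 1.4 Method

We work with the adjoint equation, as Fabes and Stroock do [FS]. As in [HZ, L+], we average $a$ against $\mu$, bound the variation of these averages across scales, and absorb an error for $q$ near 1.

The new point is that no regularization has to commute with the equation. Hörmander's theorem for frozen coefficients shows that, at each point and scale, the oscillation of $\mu$ decays up to a *weak* oscillation of $a$. A martingale argument makes the latter square-summable. This is a quantitative relative of the blow-up argument of De Philippis and Rindler [DR], in the spirit of the square-function criterion of [FKP].

In the second half of the proof, positivity is transported along single flow lines. An ink-spots argument then lets us move against the drift outside a small set. It replaces the Poincaré inequality of the trajectorial method.

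## 2. Tools

Throughout, points range over a fixed compact subset of $\Omega$, and radii are less than a small $r_0$ that may be decreased finitely many times. Euclidean balls about the origin are denoted $\mathbb B_\rho$. We use four known results.

**(T1) Scaling** ([NSW]; see [S, §§3.3, 3.5] and [SS, §7.1]). Lebesgue measure is doubling for $d$. There are $\xi\in(0,1)$ and smooth charts $\Phi=\Phi_{x,r}:\mathbb B_1\to B(x,r)$ with $\Phi(0)=x$ and $B(x,\xi r)\subset\Phi(\mathbb B_{1/2})$. Uniformly in $x$ and $r$:

- the pullbacks of the fields $r^{d_j}Y_j$ are bounded in every $C^k$, and at each point some $n$ of them have determinant bounded away from zero;
- $h=|\det D\Phi|/|B(x,r)|$ and $1/h$ are bounded in every $C^k$.

**(T2) Uniform hypoellipticity** ([H, Ko]; for uniformity see [CHT, Appendix B.1]). Let $P=\sum_{i\ge1} Z_i^2+Z_0$ range over a family on $\mathbb B_1$ whose fields are bounded in every $C^k$ and whose commutators of bounded length span uniformly. Let $\zeta,\zeta'\in C_c^\infty(\mathbb B_1)$ with $\zeta'=1$ near $\operatorname{supp}\zeta$, and let $\sigma,\sigma'\in\mathbb R$. Then, for all distributions $T$ and with $C$ independent of $P$,
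$$\|\zeta T\|_{H^\sigma}\le C\big(\|\zeta'PT\|_{H^\sigma}+\|\zeta'T\|_{H^{\sigma'}}\big).$$

**(T3) Adjacent dyadic systems** ([HK, §4], reindexed). Let $S$ be a compact, geometrically doubling metric space and let $r_k=2^{-k}R$. There are finitely many refining sequences $(\mathcal P_k^\iota)_{k\ge0}$ of finite Borel partitions of $S$ with two properties. The cells of $\mathcal P^\iota_k$ have diameter at most $Ar_k$. Every set of diameter at most $2r_k$ lies in a cell of $\mathcal P_k^\iota$ for some $\iota$. The number of sequences and $A\ge1$ depend only on the doubling constant.

**(T4) Accessibility** [Kr]. If $Z_0,\dots,Z_m$ satisfy Hörmander's condition near $0$, there are indices $i_1,\dots,i_n$ and arbitrarily small $t^*\in(0,\infty)^n$ at which $t\mapsto e^{t_nZ_{i_n}}\cdots e^{t_1Z_{i_1}}0$ has rank $n$.

We record some consequences of (T1). Comparing admissible curves with Euclidean segments gives, for $z\in\mathbb B_{1/2}$ and small $\theta$,
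$$\Phi(z+\mathbb B_{c\theta^s})\subset B(\Phi(z),\theta r)\subset\Phi(z+\mathbb B_{C\theta}).\tag{2.1}$$
Together with doubling this gives, for some $Q\ge1$ and all $\theta\le1$,
$$c\theta^Q\le|B(x,\theta r)|/|B(x,r)|\le C\theta^n.\tag{2.2}$$
Locally, $d(y,z)\le C|y-z|^{1/s}$. By (2.1), steps are equicontinuous: for each $\varepsilon$ there is $\varepsilon'$ such that every $r$-step $\Sigma$ maps $B(x,\varepsilon'r)$ into $B(\Sigma x,\varepsilon r)$.

Let $|\phi|_{k,r}$ be the largest supremum of a derivative of $\phi$, of order at most $k$, along the fields $r^{d_j}Y_j$. For $\phi$ supported in the chart, it is comparable to $\|\phi\circ\Phi\|_{C^k}$. We have
$$|\phi(y)-\phi(z)|\le C|\phi|_{1,r}\,d(y,z)/r.$$
Each ball $B(x,r)$ has a *cutoff* $\chi\in C_c^\infty(B(x,r))$ with $0\le\chi\le1$, $\chi=1$ on $B(x,\xi r)$ and $|\chi|_{k,r}\le C_k$.

The local maximal operator $\mathbf M$ of $d$ is of weak type $(1,1)$. Its $L^q$ norm is at most $C/(q-1)$ for $1<q\le2$.

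**Lemma 4.** *There is $\varepsilon_0\in(0,1)$ such that, for all $x$ and $r$:*

1. *$\mathcal R_n(x,r)$ and $\{z:x\in\mathcal R_n(z,r)\}$ each contain a ball of radius $\varepsilon_0r$;*
2. *every point of $B(x,\varepsilon_0r)$ is reached from $x$ by $2n$ $r$-steps, not necessarily forward.*

*Proof.* The rescaled systems have compact closure in $C^\infty(\mathbb B_1)$, and every system in the closure satisfies Hörmander's condition. Apply (T4) to one such system. By the inverse function theorem, for all nearby systems the map in (T4) covers a Euclidean ball of fixed radius about the image of $t^*$. Composing with the inverse of the flow for the times $t^*$, we cover a fixed ball about $0$. Compactness and (2.1) give the claims. For the second set in (1), replace $X_0$ by $-X_0$. ∎

## 3. Proof of Theorem 3

### Step 0. Reduction to divergence-free fields

On $\Omega\times(0,2)$, with last variable $\tau$, put
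$$\hat X_i=X_i-(\operatorname{div}X_i)\,\tau\partial_\tau\quad(0\le i\le m),\qquad \hat X_{m+1}=\partial_\tau.$$
These fields are divergence-free and satisfy Hörmander's condition. Lifting curves shows that $B\times[1-R,1+R]$ lies in a lifted ball of radius $CR$. That ball therefore has volume at least $R|B|$.

Let $\hat a=\operatorname{diag}(a,\lambda)$ and $\hat\mu=\mu\otimes R^{-1}\chi((\tau-1)/R)\,d\tau$, where $\chi\in C_c^\infty(-1,1)$ is a probability density. The new terms in the lifted operator are multiples of $\partial_\tau X_i\phi$, $\partial_\tau\phi$ and $\partial_\tau^2\phi$. Their coefficients are polynomial in $\tau$ and bounded in $x$. Integrating them by parts in $\tau$ gives (1.3) for $\hat\mu$, with
$$\hat\nu=C(\mu+\nu)\otimes R^{-1}1_{\{|\tau-1|\le R\}}d\tau.$$
The conclusion for $\hat\mu$ implies the conclusion for $\mu$, since the factors $R^{1/q-1}$ cancel.

We may thus assume that all $X_i$, and hence all $Y_j$, are divergence-free. Let $1<q\le1+1/(2Q)$. **All constants in Steps 1–5 are independent of $q$.**

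### Step 1. Approximation at one scale

Let $r_k=2^{-k}R$ and $V_k(x)=|B(x,r_k)|$. Apply (T3) to $S=\operatorname{supp}\mu$. Put $B_k(x)=B(x,2Ar_k)$ and $\kappa=2A/\xi$. For a signed measure $\sigma$ define
$$\|\sigma\|_{k,x}=\frac1{V_k(x)}\sup\Big\{\Big|\int\phi\,d\sigma\Big|:\ \phi\in C_c^\infty(B(x,\kappa r_k)),\ |\phi|_{n+4,r_k}\le1\Big\}.$$
We identify a constant $c$ with the measure $c\,dx$. Define also
$$D_k(x)=\frac{\mu(B_k(x))}{V_k(x)},\qquad H_k(x)=2^{-k}\frac{\nu(B(x,r_k))}{V_k(x)},$$
$$G_k(x)=\frac1{V_k(x)}\min_{\bar a\in\mathcal A}\sup\Big\{\Big|\int\psi\,(a-\bar a)\,d\mu\Big|:\ \psi\in C_c^\infty(B(x,r_k)),\ |\psi|_{1,r_k}\le1\Big\}.$$
These are Borel functions of $x$. Testing with the cutoff of $B(x,\kappa r_k)$ gives, for every $c\in\mathbb R$,
$$D_k(x)\le C\big(\|\mu-c\|_{k,x}+|c|\big).\tag{3.1}$$

**Lemma 5.** *There is $C_1\ge1$ such that for each large integer $l$ there is $\delta_l>0$ with the following property. If $\omega>\|\mu-c\|_{k,x}$ and $G_k(x)+H_k(x)\le\delta_l\omega$, then some $c'\in\mathbb R$ satisfies*
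$$|c'-c|\le C_1\omega,\qquad\|\mu-c'\|_{k+l,x}\le C_12^{-l}\omega.$$

*Proof.* Let $\Phi=\Phi_{x,r_k}$, and let $\tilde X_i$ be the rescaled fields in this chart. Write $\phi^\Phi=\phi\circ\Phi^{-1}$. Define a distribution $T$ on $\mathbb B_1$ by
$$\langle T,h\phi\rangle=\frac1{\omega V_k(x)}\int\phi^\Phi\,d(\mu-c).$$
Then $|\langle T,\phi\rangle|\le C\|\phi\|_{C^{n+4}}$, so $T$ is bounded in $H^{-2n-4}_{\rm loc}$.

Let $\bar a$ attain the minimum in $G_k(x)$, and put $P=\bar a_{ij}\tilde X_i\tilde X_j-\tilde X_0$. These operators satisfy the hypotheses of (T2), with diffusion fields $\bar a^{1/2}\tilde X$. The $\tilde X_i$ are skew-adjoint for $h\,dz$, and $\int L_{\bar a,0}\phi^\Phi dx=0$. Hence
$$\langle PT,h\phi\rangle=\frac{r_k^2}{\omega V_k(x)}\Big(\int L_{a,0}\phi^\Phi\,d\mu+\int(\bar a-a)_{ij}X_iX_j\phi^\Phi\,d\mu\Big).$$
By (1.3) and the definition of $G_k$, this is at most $C\omega^{-1}(H_k+G_k)\|\phi\|_{C^3}$ in absolute value. Thus $PT=O(\delta_l)$ in $H^{-n-3}_{\rm loc}$. By (T2), $T$ is bounded in $H^{-n-3}_{\rm loc}$.

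Fix $l$, and consider any sequence of data satisfying the hypotheses with $\delta_l\to0$. Along a subsequence, $T\to T_\infty$ strongly in $H^{-n-4}_{\rm loc}$, the operators $P$ converge smoothly to some $P_\infty$, and $P_\infty T_\infty=0$. By (T2), $\|T_\infty\|_{C^1(\mathbb B_{1/2})}\le C_0$, where $C_0$ is independent of $l$ and of the sequence.

Put $c'=c+\omega T_\infty(0)$, and let $\phi$ be a test function for $\|\cdot\|_{k+l,x}$. By (2.1), $\phi\circ\Phi$ is supported in $\mathbb B_{C2^{-l}}$. Its $H^{n+4}$ norm is bounded in terms of $l$. We have
$$\frac1{\omega V_{k+l}}\int\phi\,d(\mu-c')=\frac{V_k}{V_{k+l}}\langle T-T_\infty,h\,(\phi\circ\Phi)\rangle+\frac1{V_{k+l}}\int\phi\,\big(T_\infty^\Phi-T_\infty(0)\big)dx.$$
The first term tends to zero uniformly in $\phi$. The second is at most $CC_02^{-l}$ in absolute value, with $C$ independent of $l$. So the conclusion eventually holds along the subsequence, with $C_1=1+C_0+CC_0$. Hence there can be no sequence of counterexamples with $\delta_l\to0$. ∎

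### Step 2. Decay of the excess

Put $\Psi(\omega,c)=\omega^2(\omega+|c|)^{q-2}$, with $\Psi(0,0)=0$. This function increases in $\omega\ge0$, and $\Psi(t\omega,c)\le\max(t,t^2)\Psi(\omega,c)$. Define
$$e_k(x)=\inf_{c\in\mathbb R}\Psi\big(\|\mu-c\|_{k,x},c\big).$$
Fix a large $l$ with $2^{1-l}C_1^2\le\frac12$. We claim that
$$e_{k+l}\le\tfrac12e_k+C\big(G_k^2D_k^{q-2}+H_k^q\big),\tag{3.2}$$
where $G_k^2D_k^{q-2}$ means $0$ if $D_k=0$.

Take any $c$ and any $\omega>\|\mu-c\|_{k,x}$. If $G_k+H_k\le\delta_l\omega$, use Lemma 5. Since $C_1\omega+|c'|\ge(\omega+|c|)/2$,
$$e_{k+l}\le2^{-l}\Psi(C_1\omega,c')\le\tfrac12\Psi(\omega,c).$$
Otherwise $\omega\le C\max(G_k,H_k)$. Using $\|\cdot\|_{k+l,x}\le C\|\cdot\|_{k,x}$ and (3.1), we get
$$e_{k+l}\le C\Psi(\omega,c)\le C\min\big(\omega^q,\omega^2D_k^{q-2}\big)\le C\big(H_k^q+G_k^2D_k^{q-2}\big).$$
Taking the infimum over $c$ and $\omega$ proves (3.2).

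### Step 3. The coefficient errors are summable

Fix an integer $N$ and put $W(y)=\max_{k\le N}\mu(B(y,5Ar_k))/V_k(y)$. We claim that
$$\sum_{k\le N}\int G_k^2D_k^{q-2}\,dx\le C\int W^{q-1}d\mu.\tag{3.3}$$

For each system $\iota$, let $E_j$ be conditional expectation on $\mathcal P_j^\iota$ with respect to $\mu$, and let $\Delta_j=E_{j+1}a-E_ja$. We suppress $\iota$ from the notation.

Given $x$ and $k$ with $S\cap B(x,r_k)\neq\emptyset$, choose a cell $F\in\mathcal P^\iota_k$ containing this set. Then $F\subset B_k(x)$. The $\mu$-average $\bar a$ of $a$ over $F$ lies in $\mathcal A$, by convexity. For $\psi$ as in the definition of $G_k$, we have $|\psi-E_j\psi|\le C2^{k-j}$ and
$$\int\psi(a-\bar a)\,d\mu=\sum_{j\ge k}\int_F(\psi-E_j\psi)\Delta_j\,d\mu.$$
The Cauchy–Schwarz inequality and $\mu(F)\le D_kV_k$ give
$$G_k^2D_k^{q-2}(x)\le C\frac{D_k(x)^{q-1}}{V_k(x)}\sum_\iota\sum_{j\ge k}2^{k-j}\int_{B_k(x)}|\Delta_j|^2d\mu.\tag{3.4}$$

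For $y\in S$, let $W_j(y)$ be the supremum of $D_k(x)$ over all $k\le\min(j,N)$ and all $x$ such that $B_k(x)$ meets the cell of $\mathcal P_k^\iota$ containing $y$. Then $W_j$ is $\mathcal P_j^\iota$-measurable, nondecreasing in $j$, and at most $CW$.

By doubling, $\int1_{\{y\in B_k(x)\}}V_k(x)^{-1}dx\le C$. Integrating (3.4) and summing over $k\le N$ therefore bounds the left side of (3.3) by $C\sum_\iota\sum_j\int W_j^{q-1}|\Delta_j|^2d\mu$. By orthogonality of martingale differences and monotonicity of $W_j$,
$$\int W_j^{q-1}|\Delta_j|^2d\mu\le\int\big(W_{j+1}^{q-1}|E_{j+1}a|^2-W_j^{q-1}|E_ja|^2\big)d\mu.$$
The sum telescopes and $a$ is bounded. This proves (3.3).

### Step 4. The excess controls the $L^q$ norm

Let $\rho$ be an even smooth probability density on $\mathbb R^J$ with small fixed support. Define
$$P_k\phi(x)=\int\phi\Big(\exp\Big(\sum_jt_jr_k^{d_j}Y_j\Big)x\Big)\rho(t)\,dt.$$
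We take the support so small that these flows move points a distance less than $\xi r_k/10$. They preserve Lebesgue measure and $\rho$ is even, so $P_k$ is a symmetric Markov operator.

In the chart $\Phi_{x,r_k}$, the map from $t$ to the endpoint is uniformly smooth, and is uniformly a submersion near $t=0$, by (T1). For small enough support, $P_k$ therefore has a smooth symmetric kernel $p_k$ with $|p_k(x,\cdot)|_{n+4,r_k}\le C/V_k(x)$.

For $0\le k\le N$ put $f_k=P_kP_{k+1}\cdots P_N\mu$. Then
$$f_k(x)=\int\phi_{k,x}\,d\mu,\qquad\phi_{k,x}=P_N\cdots P_{k+1}\,p_k(x,\cdot).$$
The function $\phi_{k,x}$ has integral one and is supported in $B(x,r_k)$. Moreover,
$$|\phi_{k,x}|_{n+4,r_k}\le C/V_k(x)\quad\text{uniformly in }N.$$
To see this, note that $\phi_{k,x}$ is an average of compositions of $p_k(x,\cdot)$ with flows. In the chart $\Phi_{x,r_k}$, the field used in $P_i$ has $C^{n+4}$ norm at most $C2^{k-i}$. These norms are summable over $i>k$, so Gronwall's inequality bounds the composed flow in $C^{n+4}$.

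Consequently, for every $c$,
$$|f_{k+1}(y)-c|\le C\|\mu-c\|_{k,x}\qquad\text{for }y\in B(x,r_k).\tag{3.5}$$

We use the following elementary fact. If a random variable $F\ge0$ satisfies $|F-c|\le\omega$, then
$$\mathbb EF^q-(\mathbb EF)^q\le27(q-1)\Psi(\omega,c).\tag{3.6}$$
If $c\ge2\omega$, then $F\ge(c+\omega)/3$, and (3.6) follows from Taylor's formula. Otherwise $|c|\le2\omega$ and $F\le3\omega$. The left side is then at most $(3\omega)^q\max_{[0,1]}(t-t^q)\le9(q-1)\omega^q$, while $\Psi\ge\omega^q/3$.

Since $f_k=P_kf_{k+1}$, (3.5) and (3.6) give, for $k<N$,
$$\int f_{k+1}^q-\int f_k^q=\int\big[P_k(f_{k+1}^q)-(P_kf_{k+1})^q\big]\le C(q-1)\int e_k.\tag{3.7}$$

### Step 5. Absorption

Put $\mathcal D=|B|^{1-q}(\mu(B)+\nu(B))^q$. For $\sigma=\mu$ or $\sigma=\nu$, (2.2) and Fubini's theorem give
$$\int\Big(\frac{\sigma(B(x,\kappa r_k))}{V_k(x)}\Big)^qdx\le C2^{kQ(q-1)}\mathcal D\le C2^{k/2}\mathcal D.$$
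Since $e_k\le\|\mu\|_{k,x}^q$, it follows that
$$\int f_0^q+\sum_{k<l}\int e_k+\sum_{k\ge0}\int H_k^q\le C\mathcal D,$$
and that each $\int e_k$ is finite. Sum (3.2), absorb the terms $\frac12 e_k$, and use (3.3) and (3.7). We obtain
$$\int f_N^q\le C\mathcal D+C(q-1)\int W^{q-1}d\mu.\tag{3.8}$$

The operator $P_N$ moves mass by less than $r_N$, and $f_N=P_N\mu$. Hence $W(y)\le C\mathbf Mf_N(z)$ for all $z\in B(y,r_N)$. By the symmetry of $P_N$ and Hölder's inequality,
$$\int W^{q-1}d\mu\le C\int(\mathbf Mf_N)^{q-1}f_N\le C\Big(\frac C{q-1}\Big)^{q-1}\int f_N^q\le C'\int f_N^q.$$
The constant $C'$ is independent of $q$ and $N$, and $\int f_N^q<\infty$. Fix $q$ so close to 1 that the last term of (3.8) can be absorbed. Then $\int(P_N\mu)^q\le C\mathcal D$ for all $N$. Since $P_N\mu\to\mu$ weakly, Theorem 3 follows. ∎

From now on, $p=q/(q-1)$. Decreasing $q$ if necessary, we assume $p>Q$.

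## 4. The Aleksandrov estimate

Duality gives one smooth barrier that works for all coefficients at once.

**Lemma 6.** *Let $F\subset B=B(x,r)$ be compact and let $0\le g\in C(F)$. If $H>Cr^2|B|^{-1/p}\|g\|_{L^p(F)}$, there is $v\in C_c^\infty(\Omega)$ with $|v|\le H$ and $\mathcal M^+v<-g$ on $F$.*

*Proof.* Suppose not. The functions $(y,a,b)\mapsto L_{a,b}v(y)+g(y)$, with $|v|\le H$, form a convex subset of $C(F\times\mathcal A\times\{|b|\le\Lambda\})$. This subset misses the open cone of negative functions. By the Hahn–Banach theorem, some probability measure gives all of them a nonnegative integral.

Let $\mu$ be its marginal on $F$, and let $a(y),b(y)$ be the conditional means of $a,b$. Then
$$\Big|\int L_{a(y),b(y)}\phi\,d\mu\Big|\le\gamma\|\phi\|_\infty,\qquad\gamma=H^{-1}\int g\,d\mu.$$
So the integral on the left equals $\int\phi\,d\sigma$ for a measure $\sigma$ on $F$ of total variation at most $\gamma$.

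Apply Theorem 3 with $R=r/\theta$ and $\nu=R^2|\sigma|+\Lambda R\mu$. By (2.2), $\mu=f\,dx$ with
$$\|f\|_q\le C\theta^{n/p}|B|^{-1/p}(1+R^2\gamma).$$
Since $1=\int f\le|B|^{1/p}\|f\|_q$, a small fixed $\theta$ lets us absorb the first term. Hence
$$\|f\|_q\le Cr^2|B|^{-1/p}H^{-1}\|g\|_{L^p(F)}\|f\|_q<\|f\|_q,$$
which is a contradiction. ∎

*Proof of (1.1).* Let $t>\sup_{\partial U}u$, and apply Lemma 6 to the compact set $F=\{u\ge t\}\subset U$. If $\sup u>t+2H$, then $u-v$ attains its maximum over $\overline U$ at a point of $F$. There $\mathcal M^+v\ge-g$, a contradiction. Thus $\sup u\le t+2H$. ∎

## 5. Two growth lemmas

We prove the following properties in both cases (D) and (N).

**(P0)** Supersolutions are locally bounded below and have a lower semicontinuous representative. We always use this representative.

**(P1)** There is $\delta>0$ such that the following holds. If $u\ge0$ is a supersolution in $B=B(x,r)$ and $|\{u\le1\}\cap B|\le\delta|B|$, then $u\ge\frac12$ on $B(x,\xi r)$.

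**(P2)** There are $A_0$ and, for each $\varepsilon\in(0,1)$, a constant $c_\varepsilon\in(0,1)$ such that the following holds. Let $u\ge0$ be a supersolution in $B(x,A_0r)$, and let $y$ be the image of $x$ under a forward $r$-step. If $u\ge1$ on $B(y,\varepsilon r)$, then $u\ge c_\varepsilon$ on $B(x,c_\varepsilon r)$.

### 5.1 (P0) and (P1) in case (N)

Property (P0) holds by definition. Let $\chi$ be the cutoff of $B$, so that $\mathcal M^-\chi\ge-g$ with $g=Cr^{-2}$. Put $F=\operatorname{supp}\chi\cap\{u\le1\}$. For small $\delta$, Lemma 6 gives $v$ with $|v|\le\frac14$ and $\mathcal M^+v<-g$ on $F$.

Suppose the minimum of $u-\chi+v$ over $\operatorname{supp}\chi$ is less than $-\frac14$. At the minimum point $0\le u<\chi$, so the point is interior to $\operatorname{supp}\chi$ and belongs to $F$. There
$$0\ge\mathcal M^-(\chi-v)\ge\mathcal M^-\chi-\mathcal M^+v>0,$$
which is impossible. Hence $u\ge\chi-\frac12$, proving (P1).

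### 5.2 (P0) and (P1) in case (D)

We need a chain rule. Let $u$ be a subsolution. Let $\Theta\in C^1$ be nondecreasing, convex and piecewise $C^2$, with $\Theta''$ bounded. Then
$$L\Theta(u)\ge\lambda\Theta''(u)|Xu|^2\quad\text{in distributions.}\tag{5.1}$$
Indeed, by Friedrichs' lemma, the commutator of a Euclidean mollifier with a smooth field tends to zero strongly on $L^2_{\rm loc}$. The mollifications $u_k$ therefore satisfy $X_iF_i^k+X_0u_k\ge g_k$, where
$$(u_k,Xu_k,F^k,g_k)\to(u,Xu,aXu,-b\cdot Xu)\quad\text{in }L^2_{\rm loc}.$$
Multiply by $\Theta'(u_k)$, use the product rule and pass to the limit. This gives (5.1) for smooth $\Theta$. The general case follows by approximation.

Let $u$ be a subsolution in $B=B(x,r)$. Put $v=(u-t)_+$ and $w=v^2/2$. By (5.1), $\sigma=Lw$ is a measure with $\sigma\ge\lambda|Xv|^2$. By the definition of $L$,
$$\Big|\int\phi\,d\sigma+\int wX_0\phi\Big|\le C\int\Big(v|Xv|\big(|X\phi|+|\phi|\big)+v^2|\phi|\Big).\tag{5.2}$$
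Let $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $|\chi|_{1,r}\le H$, where $H\ge1$. Put $I=\int_{\operatorname{supp}\chi}v^2$. Taking $\phi=\chi^2$ and using Young's inequality gives
$$\int\chi^2d\sigma+\int\chi^2|Xv|^2\le CH^2r^{-2}I.$$

Next apply (5.2) to $\chi^2\phi$, and integrate $\int\chi^2wX_iX_i\phi$ by parts once. This shows that $\mu=\chi^2w\,dx$ satisfies (1.3), with matrix $\lambda I_m$, radius $R=r$, and
$$\nu=r^2\chi^2\sigma+CH\big(r\chi v|Xv|+v^21_{\operatorname{supp}\chi}\big)dx.$$
The mass of $\nu$ is at most $CH^2I$. Theorem 3 yields
$$[\chi v]_{2q,B}^2\le CH^2I/|B|.\tag{5.3}$$

We now run De Giorgi's iteration. Put
$$U_j=\Phi_{x,r}(\mathbb B_{1/2+2^{-j-2}}),\qquad I_j=|B|^{-1}\int_{U_j}(u-1+2^{-j})_+^2.$$
By (5.3) and the inequalities of Hölder and Chebyshev, $I_{j+1}\le C16^jI_j^{1+1/p}$. So $I_j\to0$ if $I_0$ is small. By homogeneity,
$$\operatorname*{ess\,sup}_{B(x,\xi r)}u\le C[u_+]_{2,B}.\tag{5.4}$$

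Now let $u$ be a supersolution. By (5.4) it is locally bounded below. Applying (5.4) to $u(x)-u$ at $L^2$-Lebesgue points $x$ shows that $u$ equals its essential lower limit almost everywhere. This gives (P0). Applying (5.4) to $1-u$ gives (P1).

### 5.3 The local maximum principle

**Lemma 7.** *In both cases, for every $\beta>0$, a subsolution in $B(x,2r)$ satisfies*
$$\sup_{B(x,r)}u\le C_\beta[u_+]_{\beta,B(x,2r)}.$$

*Proof.* Write $I=[u_+]_{\beta,B(x,2r)}$ and $S(t)=\sup_{B(x,tr)}u_+$. Let $1\le t<t'\le\frac32$. Then $M=S(t')$ is finite by (P0).

Suppose $M>C_\beta(t'-t)^{-Q/\beta}I$. For $z\in B(x,tr)$, Chebyshev's inequality shows that $\{u\ge M/2\}$ has density at most $\delta$ in $B(z,(t'-t)r)$. Applying (P1) to $2(M-u)/M$ gives $u(z)\le\frac34M$. So in all cases
$$S(t)\le\tfrac34S(t')+C_\beta(t'-t)^{-Q/\beta}I.$$
Iterate along $t_j=\frac32-\frac12\theta^j$, with $\theta<1$ chosen so that $\frac34\theta^{-Q/\beta}<1$. ∎

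### 5.4 Proof of (P2)

Work in the chart $\Phi_{x,A_0r}$, with $A_0$ large, and again write $X_i$ for the rescaled fields. Both classes of equations keep their form. The step is the time-one flow of $\tau'X_0+\gamma\cdot X$, where $\tau'\ge0$ and $\tau'+|\gamma|\le1/A_0$. By (2.1), $u\ge1$ on a Euclidean ball of radius $c\varepsilon^s$ about its endpoint.

Increase $\tau'$ by a small amount $\tau_\varepsilon>0$. We obtain a field $V=\tau X_0+\gamma\cdot X$ with $\tau\ge\tau_\varepsilon$, and a radius $\rho=\rho_\varepsilon>0$, such that
$$u\ge1\text{ on }e^V(\overline{\mathbb B}_{2\rho}),\qquad e^{tV}(\overline{\mathbb B}_{2\rho})\subset\mathbb B_{1/4}\quad(0\le t\le1).$$

**Case (D).** We transport Moser's logarithmic estimate along this flow. Let $\Theta(t)=t-1-\log t$ for $0<t\le1$, and $\Theta(t)=0$ for $t\ge1$. Then $\Theta'\le0$ and $\Theta''\ge(\Theta')^2$. For $\theta>0$ put $w=\Theta(u+\theta)$. Applying (5.1) to $-u$ gives $Lw\ge\lambda|Xw|^2$.

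Choose $0\le\zeta\in C_c^\infty(\mathbb B_{2\rho})$ equal to 1 on $\mathbb B_\rho$. Put $\zeta_t=\zeta\circ e^{-tV}$ and $I(t)=\int w\zeta_t^2$. Testing the inequality for $w$ with $\zeta_t^2$ gives
$$I'(t)=-\int w\,V(\zeta_t^2)\ge\int\Big(\tau\lambda|Xw|^2\zeta_t^2-C|Xw|\zeta_t\big(|X\zeta_t|+\zeta_t\big)\Big)-CI(t).$$
By Young's inequality, $I'\ge-C_\varepsilon-CI$. Since $I(1)=0$, we get $I(0)\le C_\varepsilon$. Lemma 7 gives $w\le C_\varepsilon$ on a ball $B(x,c_\varepsilon r)$. Letting $\theta\to0$ proves (P2).

**Case (N).** We build a barrier using an auxiliary variable $\eta\in\mathbb R^m$. Put
$$\hat X_i=X_i+\partial_{\eta_i}\quad(i\ge1),\qquad\hat X_0=X_0-\tau^{-1}\gamma\cdot\partial_\eta.$$
Let $\hat L_{a,b}$ be the corresponding operators, and let $\mathcal L=\partial_t+\tau\hat L_{a,b}$. Note that $\tau\hat X_0=V-\gamma\cdot\hat X$. Define
$$\psi(t,z,\eta)=\tfrac{1+t}2\rho^2-\big|e^{-tV}e^{-\eta\cdot X}z\big|^2-M_1|\eta|^4$$
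on the compact tube
$$\mathcal T=\Big\{(t,e^{\eta\cdot X}e^{tV}z',\eta):\ 0\le t\le1,\ |z'|^2+M_1|\eta|^4\le\tfrac{1+t}2\rho^2\Big\}.$$
Then $\psi\ge0$ on $\mathcal T$, and $\psi=0$ on its lateral boundary. Choose $M_1=M_1(\varepsilon)$ so large that the tube stays over $\mathbb B_{1/2}$ and that $u(z)\ge1$ on $\mathcal T\cap\{t=1\}$.

If $\eta$ is a multiple of $e\in\mathbb R^m$, the point $e^{-\eta\cdot X}z$ is constant along the integral curve of $e\cdot\hat X$ through $(z,\eta)$. This has two consequences.

- We have $\eta\cdot\hat X\psi=-4M_1|\eta|^4$, so $|\hat X\psi|\ge4M_1|\eta|^3$.
- At $\eta=0$, both $\hat X\psi$ and $(e\cdot\hat X)^2\psi$ vanish, for every $e$. Since $a$ is symmetric, $\mathcal L\psi=(\partial_t+V)\psi=\rho^2/2$ there.

In particular, $\mathcal L\psi>0$ on $\mathcal T\cap\{|\eta|\le\sigma\}$ for some $\sigma=\sigma(\varepsilon)>0$. Put $w=e^{-M_2(1-t)}\psi^2$. Then
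$$\mathcal Lw=e^{-M_2(1-t)}\big(M_2\psi^2+2\psi\mathcal L\psi+2\tau\,a\hat X\psi\cdot\hat X\psi\big).$$
For $|\eta|\ge\sigma$, the last term in the bracket is bounded below by a positive constant, and $\mathcal L\psi$ is bounded. So for large $M_2=M_2(\varepsilon)$,
$$\mathcal Lw>0\quad\text{on }\mathcal T\cap\{\psi>0\},\text{ for all }a,b.\tag{5.5}$$

Suppose that $u(z)-w$ has a negative minimum on $\mathcal T$, at $(t_0,z_0,\eta_0)$. Then $\psi>0$ and $t_0<1$ there, so $\partial_tw\le0$. Freeze $t=t_0$, and put $w_\theta=w-\theta|\eta-\eta_0|^2$ for $\theta>0$.

The function $w_\theta(z_0,\cdot)$ has a nondegenerate local maximum at $\eta_0$. By the implicit function theorem, $\phi(z)=\max_{\eta\text{ near }\eta_0}w_\theta(z,\eta)$ is smooth near $z_0$. The function $u-\phi$ has a local minimum at $z_0$, so $L_{a,b}\phi(z_0)\le0$ for some $a,b$. The function $\phi-w_\theta$ has a local minimum at $(z_0,\eta_0)$, so at that point
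$$\hat L_{a,b}w_\theta\le L_{a,b}\phi\le0.$$
Letting $\theta\to0$ contradicts (5.5).

Thus $u\ge w$ on $\mathcal T$. Taking $t=0$ and $\eta=0$ gives $u\ge e^{-M_2}\rho^4/16$ on $\mathbb B_{\rho/2}$. By (2.1), this proves (P2). ∎

## 6. Ink spots

The rest of the argument is the same in both cases. Property (P2) follows the drift in only one direction, whereas Lemma 4(2) needs both. We show that the other direction fails only on a small set. The one-dimensional estimate used for this is a form of the stacking argument in [KS].

**Lemma 8.** *There are $A_1,M_0>1$ and $\sigma\in(0,1)$ with the following property. Let $u\ge0$ be a supersolution in an open set $U'$. Let $U$ be open, with $B(x,A_1\rho)\subset U'$ for all $x\in U$, and let $M\ge M_0$. Call a ball full if $\{u\le M\}$ has density at most $\delta$ in it. If no ball $B(x,\rho)$ with $x\in U$ is full, then*
$$|\{u>M\}\cap U|\le\sigma\,|\{u>1\}\cap U'|.$$

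*Proof.* Put $E=\{u>M\}\cap U$, $G=\{u>1\}\cap U'$ and $\bar r=\rho/\varepsilon_0$. We will choose a large number $T$. We then take $A_1$ so large that all balls and arcs on which $u$ is used below lie in $U'$.

*The exceptional sets.* For $t\ge1$, let $Z_t$ be the set of points $w$ within distance $(2n+1)\bar r$ of $U$ such that $u(w)\le t$ and, for some $h\in(0,\bar r^2]$,
$$u(e^{-\tau X_0}w)>t\qquad\text{for all }\tau\in[h,Th].$$
This set is Borel, by lower semicontinuity. We claim that
$$|Z_t|\le\frac{32}{T-1}|G|.\tag{6.1}$$

Put $\tau_0=T\bar r^2$, and fix an orbit $\tau\mapsto e^{-\tau X_0}w$. Let $Z'\subset[0,\tau_0]$ be the times it spends in $Z_t$. Let $G'\subset[0,2\tau_0]$ be the times it spends in $\{u>t\}\cap U'$. Each $\tau\in Z'$ lies in an interval $I=(\tau-h,\tau+Th)$ with
$$|I\cap Z'|\le2h,\qquad|I\cap G'|\ge(T-1)h.$$
Any compact subset of $Z'$ has a finite cover by such intervals with overlap at most two. Hence $|Z'|\le\frac4{T-1}|G'|$. Now integrate in $w$. For small $r_0$, the Jacobians of these flows lie in $[\frac12,2]$, and (6.1) follows.

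*Choice of constants.* Put $\eta_0=\xi\varepsilon_0/2$. Given $\eta_j$, choose $\eta_j'\le\eta_j$ so that every $r$-step $\Sigma$ maps $B(z,\eta_j'r)$ into $B(\Sigma z,\eta_jr/2)$. Put $\eta_{j+1}=\min(c_{\eta_j},\xi\eta_j')$. These numbers do not depend on $T$.

Choose $\Gamma=\Gamma(T)>2$ such that $\Gamma c_{\eta_j}\ge1$ and $\Gamma c_{\eta_j/(2\sqrt T)}>2$ for all $j<2n$. Put
$$t_j=\Gamma^{2n+1-j},\qquad M_0=2t_0,\qquad Z=\bigcup_{j=1}^{2n}Z_{2t_j}.$$
By doubling, there is $\delta'>0$, independent of $T$, with the following property. If $\mathbf M1_Z(x)\le\delta'$, then $Z$ has density at most $\delta$ in every ball $B(z,\eta_j'r)$ with $j<2n$, $r\le\bar r$ and $d(x,z)\le2nr$. Call such points $x$ *good*. By (6.1) and the weak type bound, we can fix $T$ so that the points of $E$ that are not good have measure at most $|G|/2$.

*Spreading from a good point.* Let $x\in E$ be good. Small balls about $x$ are full. Let $\rho_x$ be the largest of $\rho/2,\rho/4,\dots$ for which $B(x,\rho_x)$ is full. Then $B(x,2\rho_x)$ is not full. We claim that
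$$B(x,2\rho_x)\subset G.\tag{6.2}$$

Put $r=2\rho_x/\varepsilon_0\le\bar r$. By Lemma 4, each point of $B(x,2\rho_x)$ is the end of a chain $x=x_0,x_1,\dots,x_{2n}$ of $r$-steps. We show by induction that
$$u\ge t_j\quad\text{on }B(x_j,\eta_jr).$$
For $j=0$ this is (P1). If the step from $x_{j+1}$ back to $x_j$ is forward, the induction step is (P2).

Otherwise $x_{j+1}=e^{\tau_1X_0}x_j$ with $0<\tau_1\le r^2$. Let $w\in B(x_{j+1},\eta_j'r)$ and $w'=e^{-\tau_1X_0}w$. Then $u\ge t_j$ on $B(w',\eta_jr/2)$. For $\tau\in[r^2,Tr^2]$, a forward $\sqrt T r$-step takes $e^{-\tau X_0}w$ to $w'$. So (P2) gives $u(e^{-\tau X_0}w)>2t_{j+1}$ for all these $\tau$.

Hence either $u(w)>2t_{j+1}$ or $w\in Z$. Since $x$ is good, (P1) applies to $u/(2t_{j+1})$ in $B(x_{j+1},\eta_j'r)$. This completes the induction. As $t_{2n}>1$, (6.2) follows.

*Conclusion.* Each ball in (6.2) is not full, so a fraction at least $\delta$ of it lies in $G\setminus E$. Vitali's covering lemma gives
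$$|G|-|E|\ge c\big(|E|-\tfrac12|G|\big).$$
The lemma follows with $\sigma=(1+c/2)/(1+c)$. ∎

**Proposition 9.** *There are $\varepsilon_1,\beta,C>0$ such that every nonnegative supersolution in $B(y,3r)$ satisfies*
$$[u]_{\beta,B(y,r)}\le C\sup_{z\in B(y,2r)}\ \inf_{B(z,\varepsilon_1r)}u.$$

*Proof.* By homogeneity, assume that the supremum is at most 1. Apply Lemma 4(1) with steps of size $2\rho/\varepsilon_0$, and then apply (P2) $n$ times. For each ball $B(z,\rho)$ this gives a point $z'$ with $d(z,z')\le C\rho$ and
$$\inf_{B(z',2\rho)}u\ge c_1\inf_{B(z,\rho)}u,$$
where $c_1\in(0,1)$ is fixed. For small $\varepsilon_1$, iteration gives
$$\inf_{B(z,2^{-k}\varepsilon_1r)}u\le c_1^{-k}\qquad\text{for }z\in B(y,\tfrac32r),\ k\ge0.\tag{6.3}$$

Put $M=\max(M_0,3/c_1)$, $\rho_k=2^{-k}\varepsilon_1r/\xi$ and $U_k=B(y,(1+2^{-k-1})r)$. By (6.3) and (P1), no ball $B(z,\rho_k)$ with $z\in U_{k+1}$ is full for the function $u/M^k$. For small $\varepsilon_1$, Lemma 8 applies with $U=U_{k+1}$ and $U'=U_k$. It gives
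$$|\{u>M^{k+1}\}\cap U_{k+1}|\le\sigma|\{u>M^k\}\cap U_k|.$$
Thus $|\{u>M^k\}\cap B(y,r)|\le C\sigma^k|B(y,r)|$. Choose $\beta>0$ with $\sigma M^\beta<1$ and sum over $k$. ∎

## 7. Proofs of Theorem 1 and estimate (1.2)

**Part (c).** Apply Proposition 9 with radius $r'=\varepsilon r/3$. For $z\in B(y,2r')$, the ball $B(z,\varepsilon_1r')$ contains a ball of half its radius centred at a point of $\mathcal R_\ell(x,r)$. At most $\ell$ applications of (P2) give
$$\inf_{B(z,\varepsilon_1r')}u\le C\inf_{B(x,cr)}u.$$
This proves the estimate for supersolutions. Lemma 7 then gives the estimate for solutions.

**Part (b).** Cover $K$ by finitely many small balls $B(y,r/2)$ with $B(y,3r)\subset\overline{\mathcal R(x_0)}$. For each of them, choose finitely many points $z_i\in\mathcal R(x_0)$ such that every ball $B(z,\varepsilon_1r)$ with $z\in B(y,2r)$ contains some $B(z_i,\varepsilon_1r/2)$.

Fix a chain of forward steps from $x_0$ to each $z_i$, and subdivide it into small steps. These finitely many chains lie in a compact subset of $\Omega$. Repeated use of (P2) gives a neighbourhood $U$ of $x_0$, independent of $u$, with
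$$\inf_{B(z_i,\varepsilon_1r/2)}u\le C\inf_Uu\quad\text{for all }i.$$
Proposition 9 and Lemma 7 now give both inequalities.

**Part (a).** By Lemma 7, $|u|\le C\|u\|_{L^1(\Omega)}$ near $K$. Use (c) with $\ell=n$ and the ball from Lemma 4(1). Let $u^-$ and $u^+$ denote the infimum and supremum of $u$ on $B(x,Cr)$. The nonnegative solutions $u-u^-$ and $u^+-u$ add up to $u^+-u^-$. Applying the weak Harnack inequality to both gives
$$u^+-u^-\le C\Big(\inf_{B(x,cr)}(u-u^-)+\inf_{B(x,cr)}(u^+-u)\Big).$$
Hence, for a fixed $\vartheta<1$,
$$\operatorname*{osc}_{B(x,cr)}u\le\vartheta\operatorname*{osc}_{B(x,Cr)}u\qquad(x\in K,\ r\le r_0).\tag{7.1}$$
Iteration gives a Hölder estimate in the metric $d$. Since $d(x,y)\le C|x-y|^{1/s}$ locally, the Euclidean estimate follows.

**Estimate (1.2).** Apply Lemma 6 on $\overline{B(x,Cr)}\subset B(x,2Cr)$. By (2.2), any $H>Cr^{2-Q/p}\|g\|_{L^p(\Omega)}$ is admissible. The functions $u-u^-+v+H$ and $u^+-u+v+H$ are nonnegative supersolutions in $B(x,Cr)$. The preceding argument gives (7.1) with the additional term $Cr^{2-Q/p}\|g\|_{L^p(\Omega)}$ on the right. Since $p>Q$, iteration proves (1.2). ∎
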